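\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lmm}{Lemma}
\newtheorem{prp}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\F}{{\bf F}}
\newcommand{\epp}{\varepsilon}

\title{Stabilized embeddings of long ellipsoids into convex toric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study symplectic embeddings of $E(1,a)\times\C^N$ into dilates of $X\times\C^N$, where $X$ is an arbitrary convex toric domain in $\C^2$, for example an arbitrary ellipsoid. We find the first two terms of the expansion of the optimal dilation factor as $a\to\infty$. They are expressed through the coordinates of one point, which is singled out by the integral affine structure on the moment image of $X$. For every $X$ the two-term formula is exact along an arithmetic progression. It is exact for all $a\ge(7+3\sqrt5)/2$ if $X$ is symmetric or is an ellipsoid of eccentricity at most $2$. The embeddings are obtained by winding a triangle around this point. The obstructions come from wall-crossing.
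\end{abstract}

\section{Introduction}

\subsection{}

Let $E(a,b)\subset\C^2$ be the ellipsoid $\pi|z_1|^2/a+\pi|z_2|^2/b\le1$. The stabilized ellipsoid embedding problem asks for the function
$$c_b^N(a)=\inf\{\lambda\,|\,E(1,a)\times\C^N\mbox{ embeds symplectically into }E(\lambda,\lambda b)\times\C^N\},$$
where $a,b\ge1$ and $N\ge1$ (see [CGHS], [MS3]). Volume gives no obstruction here, and Guth [Gu] discovered that $c_b^N(a)$ stays bounded as $a\to\infty$.

For the ball the problem is solved. Hind and Kerman [HK1] found the limit at infinity. Hind [Hi] proved by folding that $c_1^N(a)\le3a/(a+1)$. McDuff and Siegel [MS3] proved that equality holds for all
$$a\ge a_0:=(7+3\sqrt5)/2,$$
and the range $a\le a_0$ was treated in [CGH]. The results of [MS3] also cover several monotone del Pezzo surfaces and, for $a\ge a_0$, the subsets of the ball which contain the image of Hind's embedding.

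Much less is known for other ellipsoids. Cristofaro-Gardiner, Hind and Siegel [CGHS] obtained the folding bounds
\begin{equation}\label{fold}
c_b^N(a)\le\frac{(b+2)a}{b(a+1)}\quad(1\le b\le2),\qquad
c_b^N(a)\le\frac{2a}{a+b-1}\quad(2\le b\le a+1).
\end{equation}
The second one is sharp when $a>b$ are integers of opposite parity ([CGHS], [MS1]). The passage from $b=1$ to $b=2$ is left open in [CGHS]. As far as we know, for non-integral $b$ even the limit of $c_b^N(a)$ as $a\to\infty$ has not appeared in the literature.

\subsection{}

We find this limit, together with the next term, for all ellipsoids and more generally for all convex toric domains $X\subset\C^2$. It is convenient to work with the supremum $\ell(a)$ of those $\ell$ for which $E(\ell,\ell/a)\times\C^N$ embeds into $X\times\C^N$. The optimal dilation factor is then $a/\ell(a)$. We attach to the moment image of $X$ two explicit numbers $\xi\ge t>0$ and prove that
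$$ta+\xi\ \le\ \ell(a)\ \le\ ta+\xi+\frac{2\xi-t}{a-5}\qquad\mbox{for }a\ge\max(7,\xi/t).$$
If $\xi=t$, the left inequality is an equality for all $a\ge a_0$. If $\xi>t$, it is an equality for all integers $a\ge\xi/t$ of one parity.

In particular, for $1\le b\le2$ and $a\ge a_0$ we get
$$c_b^N(a)=\max\left(\frac3b,\,2\right)\frac{a}{a+1}\,.$$
For $b\ge2$ the number $b$ in the second formula of (\ref{fold}) has to be replaced by
$$B=\min(2b-\lfloor b\rfloor,\ \lfloor b\rfloor+1).$$
As a function of $b$, this grows with slope $2$ on the first half of each interval $[n,n+1]$ and is constant on the second half. Thus for non-integral $b$ the bounds (\ref{fold}) are not sharp for any large $a$.

We do not determine the term of order $1/a$ when $\xi>t$, nor the function $\ell$ for small $a$. For example, for integers $a,b\ge3$ of the same parity we obtain $c_b^N(a)$ only up to an error $O(a^{-2})$.

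\subsection{}

The construction is easiest to see when the moment image is the square $[0,2]^2$. Here $t=\xi=1$. Take a long triangle whose hypotenuse passes through the center $P=(1,1)$. We leave in place the part of the triangle to the left of $P$. The rest lies below the height $1$, and we wind it around $P$, sending horizontal lines to concentric squares with rounded corners. This map does not preserve the affine structure. However, the ellipsoid can be stretched into a string of thick pieces joined by thin ones. We put the thick pieces along the bottom side of the square. The thin pieces require only that the lattice distance from $P$ to each rational supporting line is at least $1$, and this condition makes sense for any convex set. Different turns are then separated in the extra factor $\C$ by a shear, as in [Gu] and [Hi].

For the obstructions we follow the strategy of [MS3]: rational curves with a cusp obstruct stabilized embeddings, and such curves can be found from the ordered product factorization of [KoSo] by means of [GPS] and [Re]. In the monotone case treated in [MS3] the area of a curve is determined by its cusp. In our case it is not, so we need curves in specific homology classes. We obtain them from an infinite sequence of toric models of a Hirzebruch surface, each of which serves an interval of values of $a$ of length almost $2$.

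\subsection{}

The paper has three parts. Part I contains the definitions, the main theorem and examples. Part II contains the embeddings and is elementary. Part III contains the obstructions. The result on holomorphic curves which we take from [MS2] is stated in the Appendix.

\part{}

\section{Convex toric domains}

\subsection{Definitions}

Let $\mu(z_1,z_2)=(\pi|z_1|^2,\pi|z_2|^2)$, and put $X_\Delta=\mu^{-1}(\Delta)$ for $\Delta\subset\R^2_{\ge0}$. We call $\Delta$ {\it monotone} if together with a point $(x,y)$ it contains the rectangle $[0,x]\times[0,y]$. The closed disc of area $s$ is denoted by $D(s)$. When we say that a domain embeds into a manifold, we mean that its interior embeds symplectically.

\begin{defn} A convex toric domain is a set $X_\Omega$, where $\Omega$ is compact, convex, monotone and has non-empty interior $\Omega^\circ\subset\R^2$.
\end{defn}

We fix $N\ge1$ and define for $a\ge1$
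$$\ell_\Omega(a)=\sup\{\ell\,|\,E(\ell,\ell/a)\times\C^N\mbox{ embeds into }X_\Omega\times\C^N\}.$$
Inclusions of ellipsoids show that $\ell_\Omega(a)$ is non-decreasing and $\ell_\Omega(a)/a$ is non-increasing. Hence $\ell_\Omega$ is continuous. Also $\ell_{\rho\Omega}=\rho\,\ell_\Omega$ for $\rho>0$.

Let $h(m)=\max_{v\in\Omega}\langle m,v\rangle$ be the support function. Exchanging the coordinates if necessary, we always assume that $h(0,1)\le h(1,0)$. We set
\begin{equation}\label{txi}
t=\min\left(\frac{h(0,1)}2,\ \frac{h(1,1)}3\right),\qquad
\xi=\min_{i\in\Z_{\ge0}}\bigl(h(1,i)-(i+1)t\bigr).
\end{equation}
The second minimum is attained, because $h(1,i)\ge ih(0,1)\ge2it$.

\subsection{The central point}

For a point $P\in\Omega$ the number $\inf_{m\in\Z^2\setminus0}(h(m)-\langle m,P\rangle)$ is the tropical distance from $P$ to the boundary (see [KaSh]). The meaning of (\ref{txi}) is that the point $(\xi,t)$ is at tropical distance $t$.

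\begin{lmm}\label{depth} We have $\xi\ge t$, with equality if $t=h(1,1)/3$. The point $P=(\xi,t)$ lies in $\Omega^\circ$, and
\begin{equation}\label{dist}
h(m)-\langle m,P\rangle\ge t\quad\mbox{for all }m\in\Z^2\setminus\{0\}.
\end{equation}
\end{lmm}

{\it Proof.} Let $\varphi(m)=h(m)-\langle m,P\rangle$. First take a non-zero $m=(p,q)$ with $p,q\ge0$. We have $h(p,q)\ge2t\max(p,q)$ and $h(p,p)\ge3tp$. Therefore
$$h(p,q)\ge(p+q+1)t.$$
For $p=1$ this gives $\xi\ge t$. If $h(1,1)=3t$, then the index $i=1$ gives $\xi=t$, and the last inequality reads $\varphi(m)\ge t$.

Otherwise $h(0,1)=2t$. Then $\varphi(0,1)=t$, which settles the case $p=0$. By definition $\varphi(1,i)\ge t$ for all $i\ge0$. For $p\ge1$ put $i=\lceil q/p\rceil$, so that $p\,(1,i)=m+r\,(0,1)$ with $0\le r\le p-1$. Since $\varphi$ is sublinear, $pt\le\varphi(m)+rt$. Hence $\varphi(m)\ge t$.

For arbitrary $m$ write $m=m_+-m_-$, where $m_\pm$ are the positive and negative parts. Monotonicity of $\Omega$ gives $h(m)=h(m_+)$. So $\varphi(m)=\varphi(m_+)+\langle m_-,P\rangle\ge t$, because both coordinates of $P$ are at least $t$.

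Finally, $\varphi$ is Lipschitz and homogeneous, and every ray from the origin passes arbitrarily close to non-zero lattice points. Thus (\ref{dist}) implies that $\varphi>0$ on $\R^2\setminus\{0\}$, i.e. $P\in\Omega^\circ$. $\blacksquare$

\subsection{Main theorem}

\begin{thm}\label{main} Let $X_\Omega$ be a convex toric domain and $N\ge1$.
\begin{description}
\item[a)] For $a\ge\xi/t$ one has $\ell_\Omega(a)\ge ta+\xi$.
\item[b)] For $a\ge7$ one has $\ell_\Omega(a)\le ta+\xi+(2\xi-t)/(a-5)$.
\item[c)] If $\xi=t$, then $\ell_\Omega(a)=t(a+1)$ for all $a\ge a_0$.
\item[d)] Suppose that $t=h(0,1)/2$ (this is automatic if $\xi>t$). Let $i$ be an index at which the minimum in (\ref{txi}) is attained. Then $\ell_\Omega(a)=ta+\xi$ for every integer $a\ge\xi/t$ such that $a\equiv i+1\pmod 2$.
\end{description}
\end{thm}

Part a) is proved in Section 4, and the other parts in Section 8.

\subsection{Examples}

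\subsubsection{Symmetric domains}

Suppose that $h(1,0)=h(0,1)$, for instance that $\Omega$ is symmetric about the diagonal. Then either $i=0$ or $i=1$ in (\ref{txi}) gives $\xi=t$. Hence part c) computes $\ell_\Omega(a)$ for all $a\ge a_0$.

\subsubsection{Ellipsoids}

Let $\Omega$ be the triangle with vertices $(0,0)$, $(b,0)$, $(0,1)$, where $b\ge1$. Then $c_b^N(a)=a/\ell_\Omega(a)$ and $h(1,i)=\max(b,i)$. For $b\le3/2$ we get $t=\xi=b/3$. For $b\ge3/2$ we get $t=1/2$. In this case let $n=\lfloor b\rfloor$. The minimum in (\ref{txi}) is attained at $i=n$ if $b-n\le1/2$, and at $i=n+1$ if $b-n\ge1/2$. It equals $\xi=(B-1)/2$, where $B=\min(2b-n,n+1)$.

\begin{cor} a) For $1\le b\le2$ and $a\ge a_0$ one has $c_b^N(a)=\max(3/b,2)\cdot a/(a+1)$.

b) For $b\ge3/2$ and $a\ge\max(7,B-1)$ one has
$$\frac{2a}{a+B-1+\frac{2B-3}{a-5}}\ \le\ c_b^N(a)\ \le\ \frac{2a}{a+B-1}\,.$$

c) Let $b\ge3/2$ and let $a\ge B-1$ be an integer. Then $c_b^N(a)=2a/(a+B-1)$ if $b-n\le1/2$ and $a-n$ is odd, and also if $b-n\ge1/2$ and $a-n$ is even.
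\end{cor}

For $b\in\frac12+\Z$ the last statement covers both parities.

\subsubsection{Long polydiscs}

The leading term gives the sharp constant in Guth's theorem for every convex toric domain. For the ball and the cube this is the theorem of [HK1]. The related question about Lagrangian tori in dimension four is studied in [HZ] and [HK2].

\begin{cor} The number $t$ is the supremum of those $r$ for which $D(S)\times D(r)\times\C^N$ embeds into $X_\Omega\times\C^N$ for all $S$.
\end{cor}

{\it Proof.} For $r<t$ the embeddings are given by Theorem \ref{cyl} below. Conversely, the polydisc contains $E(S,r)$. So $S\le\ell_\Omega(S/r)=tS/r+O(1)$ as $S\to\infty$, and $r\le t$. $\blacksquare$

\part{}

\section{Toric domains inside cotangent bundles}

\subsection{Cotangent lifts}

We identify $\mu^{-1}(\Omega^\circ)$ with $\Omega^\circ\times\R^2/\Z^2$ by means of action-angle coordinates. Let $(u,y,\theta_1,\theta_2)$ be coordinates on $T^*\R^2$, with the form $du\wedge d\theta_1+dy\wedge d\theta_2$. An immersion $f$ of a part of the $(u,y)$-plane into $\Omega^\circ$ lifts to the symplectic immersion
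$$\widehat f(u,y,\theta)=\bigl(f(u,y),\,(df^T)^{-1}\theta\bmod\Z^2\bigr)\in X_\Omega.$$
Two covectors $\theta,\theta'$ over the same point have the same image if and only if
\begin{equation}\label{lat}
\theta-\theta'=\bigl(\langle m,f_u\rangle,\langle m,f_y\rangle\bigr)\quad\mbox{for some }m\in\Z^2.
\end{equation}
Here $f_u,f_y$ are the partial derivatives.

\subsection{Nested discs}

We need the following variant of a construction of Traynor [Tr] and Schlenk [Sch].

\begin{prp}\label{tray} Let $\Delta=\{0\le y\le c,\ 0\le x\le w(y)\}$ be a compact monotone set, and let $\epp>0$. Then there exists $\kappa\in(0,1/2)$ with the following property. Let $U_y$, $0<y\le c+\epp$, be any family of simply connected open subsets of the $(u,\theta_1)$-plane which decreases as $y$ grows and satisfies
$${\rm area}(U_{y+\epp})>w(y)\quad\mbox{for }0\le y\le c.$$
Then the compact set $X_\Delta$ has a symplectic embedding into
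$$\{\,0<y<c+\epp,\ \ |\theta_2|\le1/2-\kappa,\ \ (u,\theta_1)\in U_y\,\}\subset T^*\R^2.$$
\end{prp}

{\it Proof.} The embedding will be a product of two maps provided by the next statement.

\begin{lmm} Let $U_1\subset\dots\subset U_n$ be simply connected open subsets of the plane, and let $0<s_1<\dots<s_n$ satisfy $s_k<{\rm area}(U_k)$. Then there is a symplectic embedding of $D(s_n)$ which maps $D(s_k)$ into $U_k$ for every $k$.
\end{lmm}

Indeed, each $U_k$ is exhausted by smooth closed discs. So we can choose successively smooth closed discs $B_k\subset U_k$ of area $s_k$, each containing the previous one in its interior. Take an orientation preserving diffeomorphism $D(s_n)\to B_n$ which sends each $D(s_k)$ to $B_k$. The difference of the two area forms has zero integral over each $D(s_k)$. Hence it has a primitive whose pull-back to each circle $\partial D(s_k)$ vanishes. The corresponding Moser isotopy preserves these circles and makes the map symplectic. $\blacksquare$

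Choose $0=y_0<\dots<y_n=c$ with steps less than $\epp/2$. The Lemma gives a map $\sigma_2$ into the $(y,\theta_2)$-plane which sends $D(y_k)$ into $(0,y_k+\epp/2)\times(-1/2,1/2)$ for $k\ge1$. Its image is compact, and this defines $\kappa$ independently of the family $U_y$. After increasing the numbers $w(y_k)$ slightly to make them positive and distinct, the Lemma also gives a map $\sigma_1$ which sends $D(w(y_k))$ into $U_{y_k+\epp}$ for $k<n$.

Let $(z_1,z_2)\in X_\Delta$ and $y_k\le\pi|z_2|^2\le y_{k+1}$. The coordinate $y$ of $\sigma_2(z_2)$ is less than $y_k+\epp$. Since $\pi|z_1|^2\le w(y_k)$, we have $\sigma_1(z_1)\in U_{y_k+\epp}\subset U_y$. Thus $\sigma_1\times\sigma_2$ is the required embedding. $\blacksquare$

\subsection{Trapezoids}

The first application is a standard use of this technique. For an integer $n\ge0$ and a real $s\ge0$ put
$$Q(n,s)=\{\,0\le y\le1,\ 0\le x\le s+n(1-y)\,\}.$$

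\begin{lmm}\label{trap} For $\rho<1$ the domain $X_{\rho Q(n+2,s)}$ embeds into $X_{Q(n,s+1)}$. Hence $\ell_{Q(n+2,s)}\le\ell_{Q(n,s+1)}$.
\end{lmm}

{\it Proof.} Let $w_1(y)=s+(n+1)(1-y)$. Apply Proposition \ref{tray} with $\epp<1-\rho$ and $U_y=(-w_1(y),1-y)\times(-1/2,1/2)$. The image lies over a compact subset $K$ of the open set $\{0<y<1,\ -w_1(y)<u<1-y\}$.

The piecewise linear map $(u,y)\mapsto(u,y+\max(u,0))$ sends this open set onto $\{0<y<1,\ -w_1(y)<u<y\}$. The element $(u,y)\mapsto(y-u,y)$ of $GL(2,\Z)$ identifies the latter with the interior of $Q(n,s+1)$. Replace $\max(u,0)$ by a smooth function so close to it that $K$ is still mapped into this interior. We obtain a diffeomorphism $f(u,y)=(u,y+g(u))$.

Both components of $\theta-\theta'$ in (\ref{lat}) have absolute value less than $1$. The second one equals $m_2$, so $m_2=0$. Then the first one equals $m_1$, so $m_1=0$. Thus $\widehat f$ is injective on the image. $\blacksquare$

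\section{Attaching an infinite cylinder}

\begin{thm}\label{cyl} Let $\Delta$ be a compact monotone subset of
$$\{(x,y)\in\Omega\,|\,x\le\xi\}\ \cup\ \bigl([0,+\infty)\times[0,t]\bigr).$$
Then for every $\rho<1$ the domain $X_{\rho\Delta}\times\C$ embeds into $X_\Omega\times\C$.
\end{thm}

{\it Proof.} We construct an immersion $f$ which winds around $P=(\xi,t)$. Then we place $X_{\rho\Delta}$ in $T^*\R^2$ in such a way that $\widehat f$ is injective on each fiber. Finally we separate the sheets of $f$.

{\it Step 1. Constants.} Write
$$\Omega=\{0\le y\le h(0,1),\ 0\le x\le W(y)\},\qquad\rho\Delta=\{0\le y\le c,\ 0\le x\le w(y)\}.$$
Choose $\epp>0$ with $2\epp<(1-\rho)t$. Then $(2\epp,2\epp)\in(1-\rho)\Omega$, so that $\rho\Omega+(2\epp,2\epp)\subset\Omega$. Since $c\le\rho h(0,1)$, we have $c+\epp<h(0,1)$. Put $V(y)=\min(W(y),\xi-\epp)$. We claim that
\begin{equation}\label{head}
V(y+\epp)>w(y)\quad\mbox{if }t-2\epp<y\le c.
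\end{equation}
Indeed, for such $y$ we have $y>\rho t$. So the point $(w(y),y)$ lies in $\rho\Omega$, and $w(y)\le\rho\xi<\xi-\epp$. The first of these facts gives $W(y+\epp)\ge w(y)+2\epp$.

Let $\kappa$ be the constant which Proposition \ref{tray} associates with $\rho\Delta$ and $\epp$.

{\it Step 2. The immersion.} The convex set $C_0=(\Omega-P)/t$ contains $0$ in its interior. By (\ref{dist}) its support function is at least $1$ on $\Z^2\setminus\{0\}$. Its boundary contains a horizontal segment which has $(0,-1)$ as an interior point. Approximate $C_0$ from inside by a polygon containing this segment, and round the corners. We get a convex set $C$ with smooth boundary such that
$$(1-\kappa)C_0\subset C\subset C_0$$
and $\partial C$ still contains a horizontal segment around $(0,-1)$.

Let $\gamma:\R\to\partial C$ be a regular counterclockwise parametrization of period $1$ such that $\gamma(u)=(u/\epp,-1)$ for $|u|\le r$. We take $r$ so small that $r<1/2$ and $tr<\epp^2$. In particular $r<\epp$. Define
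$$f(u,y)=\left\{\begin{array}{ll}
(\xi+u,\,y)&\mbox{if }u\le-\epp,\\
(g(u,y),\,y)&\mbox{if }-\epp\le u\le-r,\ \ 0\le y\le t-\epp,\\
P+(t-y)\gamma(u)&\mbox{if }u\ge-r,\ \ 0\le y\le t-\epp.
\end{array}\right.$$
For $|u|\le r$ the third formula reads $(\xi+(t-y)u/\epp,\,y)$, and at $u=-r$ its first coordinate exceeds $\xi-\epp$. So we can choose $g$ with $g_u>0$ such that $f$ is smooth. Then $f$ is an immersion.

Fix an integer $L$ with $2rL>w(0)$, and let $G=[-\xi,L+1]\times[0,t-\epp]$. At every point of $G$ and for every $m\in\Z^2\setminus\{0\}$ we have
\begin{equation}\label{thin}
\langle m,f_u\rangle=0\ \Longrightarrow\ |\langle m,f_y\rangle|\ge1-\kappa.
\end{equation}
For $u\le-r$ this holds because $m=(0,m_2)$ and $\langle m,f_y\rangle=m_2$. For $u\ge-r$ one of the vectors $\pm m$ is an outer normal to $C$ at $\gamma(u)$. Then $|\langle m,f_y\rangle|=|\langle m,\gamma(u)\rangle|$ is the value of the support function of $C$ on this vector, and it is at least $1-\kappa$.

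Since $G$ is compact, only finitely many $m$ satisfy $|\langle m,f_u\rangle|\le1$ and $|\langle m,f_y\rangle|\le1$ at some point of $G$. Therefore (\ref{thin}) implies that there is $\eta\in(0,1/2)$ for which the system
\begin{equation}\label{eta}
|\langle m,f_u\rangle|\le2\eta,\qquad|\langle m,f_y\rangle|\le1-2\kappa
\end{equation}
has no solution with $m\in\Z^2\setminus\{0\}$ and $(u,y)\in G$.

{\it Step 3. Position of the domain.} Let $R_y=(-\xi,-\xi+V(y))\times(-1/2,1/2)$. For $y>t-\epp$ we set $U_y=R_y$. For $y\le t-\epp$ we add $L$ further rectangles and a thin ribbon:
$$U_y=R_y\ \cup\ \bigcup_{k=1}^L(k-r,k+r)\times(-1/2,1/2)\ \cup\ (-\xi,L+1)\times(-\eta,\eta).$$
These sets are open and simply connected, and they decrease as $y$ grows. The area condition of Proposition \ref{tray} follows from (\ref{head}) and the choice of $L$. Let $Z\subset T^*\R^2$ be the resulting copy of $X_{\rho\Delta}$.

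The map $f$ sends the projection of $Z$ into $\Omega^\circ$. For points of $R_y$ this follows from $V\le W$. The other points with $u\le-r$ go to $(0,\xi)\times(0,t)$. Points with $u\ge-r$ go to $P+(1-y/t)(\Omega-P)$, where $y>0$.

Let $\theta\ne\theta'$ be points of $Z$ over the same $(u,y)$, and suppose that (\ref{lat}) holds. Assume first that $u$ lies under $R_y$ or under one of the $L$ rectangles. Then $f_u=(v,0)$ with $v\ge1$, and the second coordinate of $f$ equals $y$. From $|\theta_1-\theta_1'|<1$ we get $m_1=0$, and then from $|\theta_2-\theta_2'|<1$ we get $m_2=0$, which is absurd. Otherwise both points lie in the ribbon, and $m$ solves (\ref{eta}), which is impossible. Thus $\widehat f$ is injective on each fiber of $Z$.

{\it Step 4. Separation of sheets.} The map $f$ avoids $P$. Let $H(u,y)$ be the continuous branch of the argument of $f(u,y)-P$ which takes values in $(\pi/2,3\pi/2)$ for $u<0$. For $u\ge0$ it is a strictly increasing function of $u$ alone, starting from $3\pi/2$. Since $f$ is injective for $u<0$, the pair $(f,H)$ is injective. So at two different points with the same image under $f$ the values of $H$ differ by a non-zero multiple of $2\pi$. It follows that
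$$\Phi(u,y,s)=\bigl(f(u,y),\,s+H(u,y)\bigr),\qquad|s|<1,$$
is an injective immersion. Its cotangent lift sends a covector $(\theta,\zeta)$ to $((df^T)^{-1}(\theta-\zeta\,dH),\,\zeta)$. Reducing the first component modulo $\Z^2$, we obtain a symplectic immersion
$$Z\times T^*(-1,1)\to(\Omega^\circ\times\R^2/\Z^2)\times T^*\R\subset X_\Omega\times\C.$$
Two points with the same image have the same $(u,y,s)$ and the same $\zeta$. Their components $\theta,\theta'$ then satisfy (\ref{lat}), so they coincide by Step 3. It remains to note that the strip $T^*(-1,1)$ is symplectomorphic to $\C$. $\blacksquare$

\medskip

{\it Proof of Theorem \ref{main}a).} Let $\Delta$ be the triangle with vertices $(0,0)$, $(ta+\xi,0)$, $(0,t+\xi/a)$. Its part above the height $t$ is the triangle with vertices $(0,t)$, $P$, $(0,t+\xi/a)$. If $a\ge\xi/t$, then $t+\xi/a\le2t\le h(0,1)$, so this part lies in $\Omega\cap\{x\le\xi\}$. Now apply Theorem \ref{cyl} and multiply by $\C^{N-1}$. $\blacksquare$

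\part{}

If $t=h(1,1)/3$, then $X_\Omega$ lies in the ball $E(3t,3t)$, and the upper bounds will follow from [MS3]. So in Sections 5--7 we assume that $t=h(0,1)/2$, and we rescale $\Omega$ so that $t=1/2$. Then $\xi\ge1/2$. We fix an index $i$ at which the minimum in (\ref{txi}) is attained, and denote by $e\in\{0,1\}$ its residue modulo $2$.

\section{Obstructions from cuspidal curves}

\subsection{Reduction to a Hirzebruch surface}

We have $\Omega\subset Q(i,s)$, where $s=h(1,i)-i\ge0$, and $\xi=s+(i-1)/2$. The last expression does not change when $(i,s)$ is replaced by $(i-2,s+1)$. Therefore Lemma \ref{trap} gives
\begin{equation}\label{red}
\ell_\Omega\le\ell_Q,\qquad Q:=Q\bigl(e,\ \xi+(1-e)/2\bigr).
\end{equation}

Let $(M,\omega)$ be the toric K\"ahler surface with moment polygon $Q$. It is the Hirzebruch surface $\F_e$. The interior of $X_Q$ is $M\setminus D_\infty$, where $D_\infty$ is the union of the spheres over the top and the right sides of $Q$. The fiber class $F$ has area $1$. The top sphere is a section with self-intersection $-e$ and area $\xi+(1-e)/2$.

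For $j\equiv e+1\pmod2$ let $A_j$ be the class with $A_j\cdot F=1$ and $A_j^2=j-1$. It is obtained from the top section by adding $(j-1+e)/2$ fibers. Hence
\begin{equation}\label{Aj}
c_1(A_j)=j+1,\qquad\omega(A_j)=\xi+j/2.
\end{equation}
All surfaces $\F_n$ with $n\equiv e\pmod2$ are deformation equivalent to $M$ as ruled surfaces. We identify their homology groups accordingly, so that $F$ and $A_j$ correspond to each other.

\subsection{The area inequality}

Let $p>q\ge1$ be coprime. We say that a curve has a {\it $(p,q)$-cusp} at a point if it has a single branch there, and in some local coordinates $(x,y)$ the functions $y$ and $x$ vanish on this branch to the orders $p$ and $q$. For $q=1$ this is just a smooth point.

\begin{prp}\label{obs} Suppose that some $\F_n$ with $n\equiv e\pmod 2$ contains an irreducible rational curve in the class $A$ with a $(p,q)$-cusp, and that $c_1(A)=p+q$. Then $\ell_Q(p/q)\le\omega(A)/q$.
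\end{prp}

For $N=1$ this is contained in [MS2]. For large $N$ the product $M\times\C^N$ need not be semipositive, and a short additional argument is required.

\medskip

{\it Proof.} Suppose that $E(\ell,\ell q/p)\times\C^N$ embeds into $X_Q\times\C^N$, and let $\lambda<\ell/p$. Restrict the embedding to a compact ellipsoid $E$ with area factors $\lambda(q,p+\delta,a_3,\dots,a_{N+2})$ as in Theorem \ref{ms} of the Appendix. We may regard $E$ as a subset of $(M\setminus D_\infty)\times T$, where $T$ is a large flat complex torus of dimension $N$. Choose a closed neighborhood $O$ of $D_\infty$ such that $O\times T$ misses $E$.

There is a closed semipositive $(1,1)$-form $\psi$ on $M$, supported in $O$, which has integral $1$ over $F$ and integral $0$ over the top section. For $e=0$ we pull back a bump form from one of the factors. For $e=1$ the divisor $D_\infty$ is the pre-image of the line at infinity under the blow-down $M\to\C P^2$. In this case we pull back a multiple of $dd^c\chi(\log|z|^2)$, where $\chi$ is convex and non-decreasing, is constant up to a large value of its argument, and is eventually linear and non-constant.

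Put $\omega'=\omega+(1+e)(\xi-1/2)\psi$. This is a K\"ahler form, since $\xi\ge1/2$. The $\omega'$-areas of $F$ and of the top section are in the ratio $2:(2-e)$, so $[\omega']$ is a positive multiple of $c_1$. Hence $(M\times T,\omega'+\omega_T)$ is semipositive, and $E$ is a symplectically embedded ellipsoid in it.

Take an admissible almost complex structure on the completion of the complement of $E$ which coincides with the product complex structure on $O\times T$. It is tamed both by $\omega'+\omega_T$ and by $\omega+\omega_T$, because these forms agree outside $O\times T$. The same is true for a generic $J$ close to it. By Theorem \ref{ms}, applied to $\omega'$, there is a $J$-holomorphic plane in the class $A$ which is negatively asymptotic to a Reeb orbit of action $\lambda pq$.

Now we use the form $\omega+\omega_T$. The area of the plane in the complement of $E$, plus the integral of the differential of the contact form over its cylindrical end, is non-negative. By Stokes' theorem this sum equals $\omega(A)-\lambda pq$. Letting $\lambda\to\ell/p$ we get $\ell\le\omega(A)/q$. $\blacksquare$

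\section{Factorization and rational curves}

\subsection{The commutator}

For a primitive vector $(n_1,n_2)$ and a series $f\in1+\hbar\,\C[X^{n_1}Y^{n_2}][[\hbar]]$ let $\theta_{(n_1,n_2),f}$ be the automorphism $X\mapsto Xf^{-n_2}$, $Y\mapsto Yf^{n_1}$ of $\C[X^{\pm1},Y^{\pm1}][[\hbar]]$. Fix $d\ge3$ and put
$$\Theta_1=\theta_{(1,0),(1+\hbar X)^d},\qquad\Theta_2=\theta_{(0,1),(1+\hbar Y)^d}.$$
By the factorization theorem of Kontsevich and Soibelman ([KoSo], Section 10; see also [GPS], Theorem 1.4) there is a unique decomposition
$$\Theta_2^{-1}\Theta_1\Theta_2\Theta_1^{-1}=\prod^{\longrightarrow}\theta_{(n_1,n_2),f_{n_1,n_2}}\,.$$
The product is taken over coprime positive pairs in the order of increasing slope. Let $c(n_1,n_2)$ be the coefficient of $(\hbar X)^{n_1}(\hbar Y)^{n_2}$ in $\log f_{n_1,n_2}$. We use two known descriptions of this number.

The first one is due to Reineke ([Re]; we use the form given in [GP], Theorem 1). Let ${\cal M}$ be the moduli space of stable representations of dimension $(n_1,n_2)$ of the Kronecker quiver with $d$ arrows. Then $c(n_1,n_2)$ is $d/n_1$ times the Euler characteristic of the space of such representations equipped with a line in the first vector space. Thus $c(n_1,n_2)=d\,\chi({\cal M})$. The variety ${\cal M}$ is smooth and projective [Ki], and it has no odd cohomology [KW]. It is non-empty if
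\begin{equation}\label{root}
n_1^2+n_2^2<d\,n_1n_2,
\end{equation}
since then $(n_1,n_2)$ is a Schur root ([Kac], [Ki]; see also [GP], Section 4). Hence (\ref{root}) implies $c(n_1,n_2)>0$.

The second description is due to Gross, Pandharipande and Siebert ([GPS], Theorem 0.1 and Proposition 4.2). Consider the open toric surface whose fan consists of the three rays spanned by $(-1,0)$, $(0,-1)$ and $(n_1,n_2)$. Blow up $d$ distinct points on each of the first two toric divisors. Then $c(n_1,n_2)$ is a sum of genus zero relative Gromov-Witten invariants of this surface. The sum is taken over classes which have intersection number $0$ with the proper transforms of the first two divisors and $1$ with the third divisor. The moduli spaces are proper, and the invariants do not depend on the position of the points.

\subsection{Existence of curves}

\begin{prp}\label{curve} Let $m_1,m_2\in\Z^2$ be primitive vectors with $|m_1\wedge m_2|=d\ge3$. Let $n_1,n_2$ be positive integers satisfying (\ref{root}) such that $m=n_1m_1+n_2m_2$ is primitive. Let $S$ be the open toric surface with the rays $-m_1$, $-m_2$, $m$, blown up at one point on each of the first two divisors. Then $S$ contains a complete irreducible rational curve which misses the proper transforms of the first two divisors and meets the third divisor once, transversally.
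\end{prp}

{\it Proof.} The numbers $n_1,n_2$ are coprime. The lattice map $(1,0)\mapsto m_1$, $(0,1)\mapsto m_2$ defines a morphism from the toric surface of Section 6.1 to the present one. It is \'etale, because it sends the primitive generators of the three rays to primitive vectors. On each of the first two divisors it has degree $d$. We blow up the pre-images of the two given points and obtain an \'etale morphism $S'\to S$.

Since $c(n_1,n_2)\ne0$, there is a stable map of genus zero to $S'$ in one of the classes described above. The three boundary divisors of $S'$ are not complete, so no component of the image is contained in them. Hence every component has non-negative intersection with each of them. It follows that some component misses the first two divisors and has intersection number $1$ with the third. Its image in $S$ has the same properties. $\blacksquare$

\section{Curves on Hirzebruch surfaces}

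\subsection{A toric model}

Fix $j\ge6$ with $j\equiv e+1\pmod2$. We describe a toric model, in the sense of [GHK], of a Hirzebruch surface with a nodal anticanonical curve. Consider the vectors
$$v_0=(1,0),\quad v_k=(-k-4,-1)\ \ (1\le k\le j-2),\quad v_{j-1}=(-1,0),\quad v_j=(j,1).$$
They go once around the origin clockwise, and any two cyclically consecutive ones form a basis of $\Z^2$. So they define a smooth projective toric surface of Picard rank $j-1$, with boundary divisors $D_0,\dots,D_j$. The relations $v_{k-1}+v_{k+1}=-D_k^2\,v_k$ give
$$D_0^2=5-j,\qquad D_1^2=D_{j-2}^2=-1,\qquad D_j^2=0,$$
and $D_k^2=-2$ for the other $k$.

Blow up one point in the open orbit of each of $D_1$, $D_{j-2}$, $D_j$. We denote the new surface by $\widetilde\Sigma$ and the exceptional curves by $C_1$, $C_{j-2}$, $C_j$. We keep the notation $D_k$ for the proper transforms. The chain $D_1,\dots,D_j$ now has self-intersections $-2,\dots,-2,-1$. Contracting $D_j,D_{j-1},\dots,D_1$ in this order, we get a morphism $\pi:\widetilde\Sigma\to\Sigma$ to a smooth rational surface of Picard rank $2$, i.e. to a Hirzebruch surface.

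The curve $D=\pi(D_0)$ is anticanonical and has one node, and $\pi$ is a sequence of blow-ups at the corners of the boundary. Near the node choose coordinates with $D=\{xy=0\}$, such that the proper transform of the branch $y=0$ meets $D_j$. Then the orders of $(y,x)$ along $D_k$ are $(k,1)$ for $1\le k\le j$, and along that branch of $D_0$ they are $(1,0)$.

The curve $\pi(C_k)$ is smooth and rational, and $(y,x)$ vanish on it to the orders $(k,1)$. Hence $\pi(C_1)^2=0$ and
\begin{equation}\label{pull}
\pi^*\pi(C_j)=C_j+\sum_{k=1}^jkD_k.
\end{equation}
This gives $\pi(C_j)^2=j-1$ and $\pi(C_j)\cdot\pi(C_1)=1$. Thus $\pi(C_1)$ is a fiber $F$ of a ruling, $\pi(C_j)$ is a section in the class $A_j$, and $\Sigma=\F_n$ with $n\equiv e\pmod2$.

\subsection{Cusps and homology classes}

\begin{prp}\label{dense} For a dense set of reduced fractions $p/q$ in the interval
$$I_j=\Bigl[\,j-1+\frac1{j-5}\,,\ j+1\,\Bigr]$$
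the surface $\Sigma$ contains an irreducible rational curve $\Gamma$ with a $(p,q)$-cusp such that
$$c_1(\Gamma)=p+q,\qquad\Gamma\cdot A_j=\min(p,jq).$$
\end{prp}

{\it Proof.} We apply Proposition \ref{curve} to
$$m_1=-v_{j-2}=(j+2,1),\qquad m_2=-v_1=(5,1),\qquad d=j-3.$$
Let $\beta=n_1+n_2$ be a prime greater than $d$, and let $1/d\le n_1/\beta\le1-1/d$. Then
$$m=(\alpha,\beta),\qquad\alpha=5\beta+dn_1,$$
is primitive. Condition (\ref{root}) is equivalent to $n_1n_2/\beta^2>1/(d+2)$. It holds because $n_1n_2/\beta^2\ge(d-1)/d^2$ and $d\ge3$. The slopes $\sigma=\alpha/\beta$ obtained in this way are dense in $[6,j+1]$, and they are not integers.

Adding the ray spanned by $m$ to the fan gives a weighted blow-up of $\widetilde\Sigma$ at a corner of the boundary. It contains the surface $S$ of Proposition \ref{curve} as an open subset. Let $\widetilde\Gamma\subset\widetilde\Sigma$ be the image of the curve found there, and let $\Gamma=\pi(\widetilde\Gamma)$. The curve $\widetilde\Gamma$ misses $C_j$, and it meets the boundary only at this corner, with a single branch. Its intersection numbers with the two divisors through the corner are the coefficients of $m$ in the corresponding basis.

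If $\sigma>j$, then $m=\beta v_j+(\alpha-j\beta)v_0$. The orders of $(y,x)$ on $\Gamma$ are
$$(p,q)=\beta\,(j,1)+(\alpha-j\beta)(1,0)=(\alpha,\beta),$$
and (\ref{pull}) gives $\Gamma\cdot A_j=j\beta=jq$. These fractions $p/q$ are dense in $[j,j+1]$.

If $\sigma<j$, then $m=\beta v_j+(j\beta-\alpha)v_{j-1}$. In this case
$$(p,q)=\beta\,(j,1)+(j\beta-\alpha)(j-1,1),\qquad\frac pq=j-1+\frac1{j+1-\sigma}\,,$$
and (\ref{pull}) gives $\Gamma\cdot A_j=j\beta+(j-1)(j\beta-\alpha)=p$. These fractions are dense in the rest of $I_j$.

In both cases $(p,q)$ is the image of $m$ under an element of $GL(2,\Z)$, so $p$ and $q$ are coprime. Finally, $c_1(\Gamma)=D\cdot\Gamma=p+q$. $\blacksquare$

\begin{cor}\label{bound} Let $\nu=(2\xi-1)/(j-3)$. Then for all $a\in I_j$
$$\ell_\Omega(a)\le\frac a2+\xi+\nu\left(1-\frac{|a-j|}2\right).$$
\end{cor}

{\it Proof.} Evaluating both sides on $F$ and $A_j$ and using (\ref{Aj}), we see that $[\omega]=\frac{1-\nu}2\,c_1+\nu A_j$. Let $a=p/q$ be as in Proposition \ref{dense}. By (\ref{red}) and Proposition \ref{obs}
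$$\ell_\Omega(a)\le\frac{\omega(\Gamma)}q=\frac{1-\nu}2\,(a+1)+\nu\min(a,j).$$
Since $2\min(a,j)=a+j-|a-j|$ and $\nu(j-3)=2\xi-1$, the right hand side is the expression in the statement. The inequality extends to all of $I_j$ by continuity. $\blacksquare$

\section{Upper bounds}

\subsection{End of the proof of Theorem \ref{main}}

{\it Part d).} We may assume that $t=1/2$. Let $a=j\ge2$ be an integer with $j\equiv e+1\pmod2$. The surface $\F_{j-1}$ contains a smooth section in the class $A_j$. Proposition \ref{obs} with $(p,q)=(j,1)$, together with (\ref{red}) and (\ref{Aj}), gives $\ell_\Omega(j)\le j/2+\xi$. The value $a=1$ is allowed only if $\xi=1/2$, and then $\ell_\Omega(1)\le1$ by the non-squeezing theorem [Gr]. The opposite inequality is part a).

{\it Part c).} By [MS3], Theorem A, the function $\ell$ of the ball $E(3t,3t)$ equals $t(a+1)$ for $a\ge a_0$. By [MS3], Theorem E, the same holds for $\C P^1\times\C P^1$ with both factors of area $2t$, already for $a\ge3+2\sqrt2$. If $t=h(1,1)/3$, then $X_\Omega$ is contained in this ball. Otherwise we may assume that $t=h(0,1)/2=1/2=\xi$. Then $Q$ in (\ref{red}) is either $Q(1,1/2)$ or $Q(0,1)$. In the first case $X_Q$ is contained in the ball, and in the second case it embeds into the product of spheres. So $\ell_\Omega(a)\le t(a+1)$, and part a) gives equality.

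{\it Part b).} If $t=h(1,1)/3$, then $\xi=t$ and the claim follows from c), since $a_0<7$. Otherwise we may assume that $t=h(0,1)/2=1/2$. Given $a\ge7$, choose $j\equiv e+1\pmod2$ with $j-1<a\le j+1$. Then $j\ge6$ and $0\le\nu\le(2\xi-1)/(a-5)$.

If $a\in I_j$, Corollary \ref{bound} gives $\ell_\Omega(a)\le a/2+\xi+\nu$. If not, let $a'$ be the left end of $I_j$. Then $a<a'\le j$ and $a'-a<1/(j-5)\le1/(a-5)$. Hence
$$\ell_\Omega(a)\le\ell_\Omega(a')\le\frac a2+\xi+\nu+\frac1{2(a-5)}\,.$$
In both cases $\ell_\Omega(a)\le a/2+\xi+(2\xi-1/2)/(a-5)$. $\blacksquare$

\subsection{The next term}

The numbers $t$ and $\xi$ retain very little of $\Omega$. For example, the ellipsoids $E(1,b)$ with $7/2\le b\le4$ and the polydisc $D(2)\times D(1)$ all have $t=1/2$ and $\xi=3/2$. By Theorem \ref{main} their functions $\ell$ coincide at all odd $a\ge3$ and differ by $O(1/a)$ elsewhere.

\medskip

\noindent{\bf Question}. Is $\ell_\Omega(a)$ determined, for all sufficiently large $a$, by $t$, $\xi$ and the parities of the minimizing indices in (\ref{txi})?

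\appendix

\section{Planes with an ellipsoidal end}

The following statement combines Theorems A, D, E, Corollary F and the stabilization invariance (Section 2.6) of [MS2]. An almost complex structure on the completion of the complement of an ellipsoid is called admissible if it is tame on the compact part and cylindrical, in the usual sense of symplectic field theory, on the negative end. Since tameness is an open condition on the symplectic form, the counts below do not change when the form is deformed.

\begin{thm}\label{ms} (McDuff-Siegel) Let $M$ be a closed symplectic $4$-manifold, $A\in H_2(M,\Z)$, and let $p>q\ge1$ be coprime integers with $p+q=c_1(A)$. There is an integer $n_{M,A}(p,q)$ with the following properties.

a) It is positive if $M$ is a projective surface containing an irreducible rational curve in the class $A$ with a $(p,q)$-cusp (and possibly other singularities).

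b) Let $T$ be a closed symplectic manifold of dimension $2N$ such that $M\times T$ is semipositive. Let $E\subset M\times T$ be an embedded ellipsoid with rationally independent area factors $\lambda(q,p+\delta,a_3,\dots,a_{N+2})$, where $\delta>0$ is sufficiently small and all $a_k>pq$. Let $J$ be a generic admissible structure on the completion of the complement of $E$. Then $n_{M,A}(p,q)$ is the signed number of $J$-holomorphic planes in the class $A$ which are negatively asymptotic to the Reeb orbit of action $\lambda pq$.
\end{thm}

\vspace{5mm}

\noindent{\bf References}

\vspace{2mm}
{\parindent=0pt\parskip=2mm

[CGH] D.~Cristofaro-Gardiner, R.~Hind, {\it Symplectic embeddings of products}, Comment. Math. Helv. {\bf 93} (2018), and arXiv:1508.02659.

[CGHS] D.~Cristofaro-Gardiner, R.~Hind, K.~Siegel, {\it Higher symplectic capacities and the stabilized embedding problem for integral ellipsoids}, J. Fixed Point Theory Appl. {\bf 24} (2022), and arXiv:2102.07895.

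[GHK] M.~Gross, P.~Hacking, S.~Keel, {\it Mirror symmetry for log Calabi-Yau surfaces I}, Publ. Math. IHES {\bf 122} (2015).

[GP] M.~Gross, R.~Pandharipande, {\it Quivers, curves, and the tropical vertex}, Port. Math. {\bf 67} (2010), and arXiv:0909.5153.

[GPS] M.~Gross, R.~Pandharipande, B.~Siebert, {\it The tropical vertex}, Duke Math. J. {\bf 153} (2010), and arXiv:0902.0779.

[Gr] M.~Gromov, {\it Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. {\bf 82} (1985).

[Gu] L.~Guth, {\it Symplectic embeddings of polydisks}, Invent. Math. {\bf 172} (2008).

[Hi] R.~Hind, {\it Some optimal embeddings of symplectic ellipsoids}, J. Topol. {\bf 8} (2015), and arXiv:1409.5110.

[HK1] R.~Hind, E.~Kerman, {\it New obstructions to symplectic embeddings}, Invent. Math. {\bf 196} (2014); correction, ibid. {\bf 214} (2018).

[HK2] R.~Hind, E.~Kerman, {\it New constraints on Lagrangian embeddings and the shape invariant}, arXiv:2602.10291.

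[HZ] R.~Hind, J.~Zhang, {\it The shape invariant of symplectic ellipsoids}, arXiv:2010.02185.

[Kac] V.~Kac, {\it Infinite root systems, representations of graphs and invariant theory}, Invent. Math. {\bf 56} (1980).

[KaSh] N.~Kalinin, M.~Shkolnikov, {\it Introduction to tropical series and wave dynamic on them}, arXiv:1706.03062.

[Ki] A.~King, {\it Moduli of representations of finite dimensional algebras}, Quart. J. Math. {\bf 45} (1994).

[KoSo] M.~Kontsevich, Y.~Soibelman, {\it Affine structures and non-archimedean analytic spaces}, in {\it The unity of mathematics}, Progr. Math. 244, Birkh\"auser, 2006.

[KW] A.~King, C.~Walter, {\it On Chow rings of fine moduli spaces of modules}, J. Reine Angew. Math. {\bf 461} (1995).

[MS1] D.~McDuff, K.~Siegel, {\it Symplectic capacities, unperturbed curves, and convex toric domains}, arXiv:2111.00515.

[MS2] D.~McDuff, K.~Siegel, {\it Ellipsoidal superpotentials and singular curve counts}, arXiv:2308.07542.

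[MS3] D.~McDuff, K.~Siegel, {\it Sesquicuspidal curves, scattering diagrams, and symplectic nonsqueezing}, arXiv:2412.00561.

[Re] M.~Reineke, {\it Poisson automorphisms and quiver moduli}, J. Inst. Math. Jussieu {\bf 9} (2010).

[Sch] F.~Schlenk, {\it Embedding problems in symplectic geometry}, de Gruyter Expositions in Mathematics 40, 2005.

[Tr] L.~Traynor, {\it Symplectic packing constructions}, J. Differential Geom. {\bf 42} (1995).

}

\end{document}
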